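\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theor]{Remark}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\kiss}{Kiss}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Hyp}{{\mathbb H}}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\qq}{\mathfrak q}
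\newcommand{\bb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}

\title[Kissing numbers beyond the exponent $4/3$]{Kissing numbers of hyperbolic $3$-manifolds\\beyond the exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct closed hyperbolic $3$-manifolds whose number of systoles is at least the volume to the power $\frac43+\delta$, for an explicit $\delta>0$. The best exponent previously known, for surfaces as well as for $3$-manifolds, was $\frac43$. In dimension two the construction gives closed surfaces of genus $g$ with $g^{4/3+\delta}$ closed geodesics of one and the same length, which exceeds the systole length by at most $g^{-\delta}$.
\end{abstract}
\maketitle

\section{Introduction}

A {\it systole} of a hyperbolic manifold $M$ is a shortest closed geodesic. We write $\sys(M)$ for its length and $\kiss(M)$ for the number of unoriented systoles. The latter is called the {\it kissing number}, after the corresponding invariant of a Euclidean lattice, and the basic problem is to find how fast it can grow with the volume.

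The known upper bounds are almost quadratic. Parlier \cite{Parlier} proved that a closed surface of genus $g$ has $O(g^2/\log g)$ systoles, and Fanoni and Parlier \cite{FP} extended this to surfaces of finite area. Fortier Bourque and Petri \cite{FBP} obtained the bound $O(\vol(M)^2/\log(1+\vol(M)))$ for closed manifolds of any fixed dimension.

The best examples are congruence covers of a fixed arithmetic manifold. Buser and Sarnak \cite{BS} used such covers to find surfaces with systole length $\frac43\log g-O(1)$, and Katz, Schaps and Vishne \cite{KSV} extended their argument to number fields. Schmutz Schaller \cite{Schmutz1} used them to find surfaces with $g^{4/3-\varepsilon}$ systoles, and he conjectured that $\frac43$ is the right exponent (see also \cite{Schmutz2}). In dimension three, D\'oria and Murillo \cite{DM} obtained the exponent $\frac{31}{27}$ with cusped manifolds. D\'oria, Freire and Murillo \cite{DFM} then found closed $3$-manifolds with
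$$\kiss(M)\geq C\,\frac{\vol(M)^{4/3}}{\log\vol(M)}.$$
The exponents they obtain in higher dimensions are smaller.

The number $\frac43$ has the same origin in dimensions two and three. A principal congruence subgroup whose level has norm $N$ has index about $N^3$, and its traces are congruent to $2$ modulo the square of the level. The first available trace is then shared by about $N^4$ conjugacy classes. Our main result is that this is not the true order of growth in dimension three.

\begin{theor}\label{thm:main}
For every sufficiently large $v$ there is a closed orientable arithmetic hyperbolic $3$-manifold $M$ with $\vol(M)\leq v$ and
$$\kiss(M)\geq v^{\frac43+\frac1{10000}}.$$
For an unbounded set of values of $v$, the exponent can be raised to $\frac43+\frac1{5000}$.
\end{theor}

To our knowledge these are the first real hyperbolic manifolds, in any dimension, with a kissing number exponent larger than $\frac43$. For surfaces we prove the following.

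\begin{theor}\label{thm:surfaces}
Let $\delta=\frac1{10000}$. There are closed orientable arithmetic hyperbolic surfaces $S$ of arbitrarily large genus $g$ with at least $g^{\frac43+\delta}$ primitive closed geodesics of exactly the same length $\ell_*$, where
$$\sys(S)\leq \ell_*\leq \sys(S)+g^{-\delta}.$$
\end{theor}

We do not prove that these geodesics are systoles, so Theorem \ref{thm:surfaces} does not decide whether $\frac43$ is the right exponent for surfaces. It does show that this exponent cannot be established by any argument that tolerates an error of $g^{-\delta}$ in the lengths. Remark \ref{rmk:difference} explains where the two dimensions differ.

Here is the idea. We enlarge a principal congruence subgroup by allowing its elements to be $+1$ or $-1$, independently, at each of $\omega$ primes dividing the level. This divides both the volume and the number of the old systoles by $2^\omega$, so it gains a factor $2^{\omega/3}$ over $\vol^{4/3}$. In general it also creates much shorter geodesics. To prevent this we work over a quadratic extension $K/L$, and we choose the level $\nu$ so that $\nu^{-2}$ has poles at the $\omega$ primes while its trace to $L$ has none. The trace to $L$ of $(2-\tr\gamma)/\nu^2$ is then an algebraic integer, whatever the signs of $\gamma$ are, and this keeps $\gamma$ long.

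For the gain to be a power of the volume, $\omega$ has to be proportional to $\log\vol$. We achieve this by letting $L$ run through a class field tower with many primes of small norm. Such towers are due to Golod and Shafarevich and to Hajir, Maire and Ramakrishna \cite{HMR}. The idea of using them to turn a constant gain at each prime into a gain in an exponent comes from OpenAI's disproof of the unit distance conjecture, for which we follow Sawin \cite{Sawin}. Producing systoles as powers of elements with a common trace goes back to Schmutz Schaller, and congruence subgroups enlarged by a single central involution appear in \cite{DFM}.

Section \ref{sec:fields} constructs the fields and the level. In Section \ref{sec:length} we define the manifolds and find their shortest geodesics. In Section \ref{sec:count} we count these geodesics and prove the two theorems. We have not tried to optimize $\delta$.

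\section{Number fields and levels}\label{sec:fields}

For a number field $F$ we denote by $\OO_F$ its ring of integers and by $D_F$ the absolute value of its discriminant. We write $\Nm$ for the absolute norm of an ideal, or of the ideal generated by an element. We fix the constants
$$R=\exp(10^7),\qquad s=2\cdot10^{10}.$$
The number $R$ will bound a root discriminant, and we also use it to absorb smaller numerical constants.

Let $P_0$ be the set of the first $10^6$ odd primes and let $P$ be the set of the next $10^{11}$ primes. The $m$-th prime is less than $m(\log m+\log\log m)$ for $m\geq6$. So the primes in $P_0$ are less than $e^{17}$ and those in $P$ are less than $e^{29}$.

The first lemma is a version of the towers in \cite{HMR,Sawin}.

\begin{lemma}\label{tower}
For every power of two $d\geq2$ there is a totally real field $L$ of degree $d$, obtained from $\Q$ by successive quadratic extensions, such that $D_L\leq R^d$ and every prime of $L$ above $P$ is unramified and of residue degree at most $2$.
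\end{lemma}

\begin{proof}
Let $k$ be the real quadratic field generated by the square root of $\prod_{p\in P_0}p$. Then $D_k^{1/2}\leq R$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $k$ unramified at all finite and infinite places, and let $a$ be its minimal number of generators. By genus theory $a\geq10^6-2$, and by a theorem of Shafarevich $G$ has a presentation with $a$ generators and at most $a+2$ relations \cite[Theorem 10.7.12]{NSW}.

We add a relation for each prime of $k$ above $P$. For a split prime we kill the square of a Frobenius element. For an inert prime we kill a Frobenius element itself; it lies in the commutator subgroup because the prime is principal. The new relations lie in the Frattini subgroup, so the quotient still needs $a$ generators. It has at most $a+2+2\cdot10^{11}\leq a^2/4$ relations, and so it is infinite by the Golod--Shafarevich theorem \cite[Section 3.9]{NSW}.

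The quotient therefore has an infinite chain of open subgroups, each of index two in the previous one. Their fixed fields are unramified over $k$ and have the required properties.
\end{proof}

We also need an approximation statement whose constant is only exponential in the degree. It is a standard application of Poisson summation. For an archimedean place $u$ we set $m_u=1$ if $u$ is real and $m_u=2$ if it is complex.

\begin{lemma}\label{approx}
Let $F$ have degree $m$ and let $\bb\subset\OO_F$ be a nonzero ideal. For each archimedean place $u$, let $z_u\in F_u$ and $\rho_u>0$. If
$$\prod_u\rho_u^{m_u}\geq40^mD_F\Nm(\bb),$$
then every residue class modulo $\bb$ contains an element $x$ with $|x_u-z_u|\leq\rho_u$ for all $u$.
\end{lemma}

\begin{proof}
Identify $F\otimes\R$ with $\R^m$ using the coordinate $x_u/\rho_u$ at a real place, and the real and imaginary parts of $\sqrt2\,x_u/\rho_u$ at a complex place. It is enough to show that every translate of $[-1,1]^m$ meets the lattice $\bb$.

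Under the trace pairing, the dual lattice is a fractional ideal of norm $(D_F\Nm(\bb))^{-1}$. For a vector $\xi$ of the dual lattice, with coordinates $\xi_1,\dots,\xi_m$, put $\Pi(\xi)=\prod_j(1+|\xi_j|)$. If $\xi$ corresponds to $\alpha\in F^\times$, then
$$\Pi(\xi)^2\geq\prod_u(\rho_u|\alpha_u|)^{m_u}\geq40^m.$$
In particular every half-open unit cube contains at most one dual vector, so $\sum_\xi\Pi(\xi)^{-2}\leq(2\zeta(2))^m<4^m$.

Let $f$ be the fourfold convolution of the uniform probability density on $[-\frac14,\frac14]^m$. It is supported in $[-1,1]^m$, and
$$\hat f(\xi)=\prod_j\left(\frac{\sin(\pi\xi_j/2)}{\pi\xi_j/2}\right)^4\leq8^m\,\Pi(\xi)^{-4}.$$
Thus $\sum_{\xi\neq0}|\hat f(\xi)|\leq(32/40)^m<\hat f(0)$. By Poisson summation, the sum of $f$ over any translate of $\bb$ is positive.
\end{proof}

From now on $d$ is a sufficiently large power of two, $L$ is given by Lemma \ref{tower}, and $n\in\{2,3\}$ is the dimension of the manifold to be constructed. Let $w_1,\dots,w_d$ be the embeddings of $L$. We regard $L$ as a subfield of $\R$ through $w_1$.

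\begin{lemma}\label{delta}
There are $\Delta\in\OO_L$ and a set $\Sigma$ of $sd$ primes of $L$ above $P$ such that:
\begin{enumerate}[(a)]
\item $|w_j(\Delta)|\leq R^2$ for all $j$, the sign of $w_1(\Delta)$ is $(-1)^n$, and $w_j(\Delta)>0$ for $j\geq2$;
\item $\Delta$ has valuation one at every prime above $2$;
\item $-\Delta$ is a nonzero square modulo every $\pp\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (b) holds on a suitable residue class modulo $4$. By Lemma \ref{approx}, this class contains an element $\Delta_0$ whose conjugates are within $160R$ of $\pm R^2/2$, with the signs prescribed in (a). Then $\Delta=\Delta_0+4a$ satisfies (a) and (b) for every integer $1\leq a\leq10^{15}$.

Let $\pp$ lie above $p\in P$. We claim that $-\Delta$ is a nonzero square modulo $\pp$ for at least $(p-1)/2$ classes of $a$ modulo $p$. This is clear if $\Delta_0$ reduces to an element of $\F_p$. Otherwise the residue field is $\F_{p^2}$, where an element is a square exactly when its norm is a square in $\F_p$. The norm of $-\Delta$ is $16$ times a monic irreducible quadratic polynomial in $a$. The Legendre symbols of the values of such a polynomial add up to $-1$, which proves the claim.

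There are at least $5\cdot10^{10}d$ primes above $P$, and each satisfies the condition in (c) for more than $40\%$ of the values of $a$. So some value of $a$ works for at least $sd$ of them.
\end{proof}

Let $K=L(\sqrt\Delta)$. It is a subfield of $\R$ if $n=2$ and of $\C$ if $n=3$, and we call the corresponding place {\it distinguished}. We denote the nontrivial automorphism of $K/L$ by $x\mapsto\bar x$, and set
$$\re x=\frac{x+\bar x}2\in L.$$
For $n=3$ this is the usual real part. The $2d-2$ embeddings of $K$ above $w_2,\dots,w_d$ are real, and we call them {\it outer}. For $n=2$ there is one further real embedding, $x\mapsto\bar x$. We have
\begin{equation}\label{eq:K}
D_K\leq D_L^2\Nm(4\Delta\OO_L)\leq R^{5d},\qquad \re(\OO_K)\subset\OO_L.
\end{equation}
The inclusion is obvious away from $2$. At a prime above $2$ the polynomial $X^2-\Delta$ is Eisenstein, so $\OO_K$ coincides there with $\OO_L[\sqrt\Delta]$.

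If $n=2$, let $\qq$ be a prime of $K$ above $5$ and set $\eta=\exp(-4\cdot10^9d)$. If $n=3$, set $\qq=\OO_K$ and $\eta=1$. We can now choose the level.

\begin{prop}\label{level}
For every $T\geq\exp(7\cdot10^{12}d)$ there is $\nu\in16\,\OO_K$ such that:
\begin{enumerate}[(a)]
\item for every $\pp\in\Sigma$, we have $\nu\in\pp\OO_K$ and $\re(\nu^{-2})$ is integral at $\pp$;
\item $3.5\leq\sigma(\nu)^2\leq3.9$ for every outer embedding $\sigma$;
\item $100^{-d}\,T\leq|\nu|^{n-1}\leq\Nm(\nu)\leq T$;
\item if $n=2$, then $\eta\leq4-\bar\nu^2\leq4\eta$, the prime $\qq$ does not divide $\nu$, and $\nu^2-4$ is not a square modulo $\qq$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\pp\in\Sigma$, choose $\varpi\in\pp\setminus\pp^2$ and, by Hensel's lemma, $b\in\OO_L$ with $b^2\equiv-\Delta\pmod{\pp^2}$. We require
$$\nu\equiv\varpi\,(b+\sqrt\Delta)\pmod{\pp^3\OO_K}.$$
Then $x=\nu/\varpi$ is integral above $\pp$, and modulo $\pp^2$ we have $x\bar x\equiv-2\Delta$ and $\re(\bar x^2)\equiv b^2+\Delta\equiv0$. It follows that
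$$\re(\nu^{-2})=\frac{\re(\bar x^2)}{\varpi^2(x\bar x)^2}$$
is integral at $\pp$, which gives (a).

For $n=2$, the norm one group of the quadratic extension of $\OO_K/\qq$ is cyclic of order at least $6$. We require $\nu$ to reduce modulo $\qq$ to the trace of a generator. This gives the two conditions at $\qq$.

Together with $16\mid\nu$, we have prescribed a class modulo $\bb=16\,\qq\prod_{\pp\in\Sigma}\pp^3\OO_K$. The primes in $\Sigma$ have norm at most $e^{58}$, so
$$\Nm(\bb)\leq6400^d\exp(6.96\cdot10^{12}d).$$
We apply Lemma \ref{approx} with
\begin{itemize}
\item center $1.92$ and radius $0.04$ at the outer embeddings,
\item center $2-\frac34\eta$ and radius $\frac14\eta$ at the embedding $x\mapsto\bar x$, if $n=2$,
\item center $2\rho$ and radius $\rho$ at the distinguished place, where $\rho^{n-1}=100^{-d}T$.
\end{itemize}
The hypothesis of the lemma holds because $T\geq R^{6d}\eta^{-1}\exp(6.96\cdot10^{12}d)$. The resulting element satisfies (b) and (d). It satisfies (c) because $\rho\leq|\nu|\leq3\rho$ and its images at the other places lie in $[1,2]$.
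\end{proof}

\section{Lengths of systoles}\label{sec:length}

We fix $T$ with
\begin{equation}\label{eq:T}
7\cdot10^{12}d\leq\log T\leq2\cdot10^{13}d,
\end{equation}
take $\nu$ from Proposition \ref{level} and write $N=\Nm(\nu)$.

Let $B$ be the quaternion algebra over $K$ ramified exactly at the real places other than the distinguished place and, if $n=2$, at $\qq$. It exists because the number of these places is even. Let $\OO$ be a maximal order of $B$. Everything in this section holds for any such order; we will choose one in Section \ref{sec:count}.

The group $\Gamma_0$ of elements of $\OO$ of reduced norm one is a cocompact lattice in $\SL_2(\R)$ or $\SL_2(\C)$. By \cite[Section 11.1]{MR}, the volume of $\Gamma_0\backslash\Hyp^n$ is
$$\frac{8\pi\,\zeta_K(2)D_K^{3/2}(\Nm(\qq)-1)}{(4\pi^2)^{2d}}\quad(n=2),\qquad\frac{\zeta_K(2)D_K^{3/2}}{(4\pi^2)^{2d-1}}\quad(n=3).$$
Since $\zeta_K(2)\leq\zeta(2)^{2d}$, this is at most $R^{8d}$ in both cases.

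By strong approximation \cite[Chapter 28]{Voight}, reduction modulo $\nu$ maps $\Gamma_0$ onto $\SL_2(\OO_K/\nu)$. For each subset of $\Sigma$, consider the scalar matrix which is $-1$ in the local factors of $\OO_K/\nu$ lying above that subset and $+1$ in all the others. These matrices form a central subgroup of order $2^{sd}$. We define $\Gamma$ to be its preimage in $\Gamma_0$, and
$$M=\Gamma\backslash\Hyp^n.$$
Note that two primes of $K$ above the same prime of $L$ always receive the same sign.

The elements of $\Gamma$ are congruent to $1$ modulo $16$, so $\Gamma$ is torsion free and $M$ is a closed orientable manifold. The group $\Gamma$ is normal in $\Gamma_0$. As the order of $\SL_2(\OO_K/\nu)$ lies between $N^3/\zeta_K(2)$ and $N^3$, we have
\begin{equation}\label{eq:index}
[\Gamma_0:\Gamma]\geq N^3\,2^{-sd}R^{-d},\qquad\vol(M)\leq N^3\,2^{-sd}R^{8d}.
\end{equation}

The following lemma is the heart of the construction.

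\begin{lemma}\label{gap}
Let $\gamma\in\Gamma\setminus\{1\}$ and $y=(2-\tr\gamma)/\nu^2$. Then $y$ is integral at every prime not above $\Sigma$, and
$$\re y=1\qquad\text{or}\qquad|\re y|\geq3.$$
\end{lemma}

\begin{proof}
Clearly $y$ is integral at the primes not dividing $\nu$. At a prime $\PP$ dividing $\nu$, write $\gamma=e+\nu X$ with $e=\pm1$ and $X\in\OO_\PP$. Taking reduced norms gives $1=1+e\nu\tr X+\nu^2\nrd X$, so
$$\tr\gamma=2e-e\nu^2\nrd X.$$
Thus $y$ is integral at $\PP$ if $e=1$, and $y-4\nu^{-2}$ is integral at $\PP$ if $e=-1$. This proves the first assertion.

The sign $e$ depends only on the prime $\pp$ of $L$ below $\PP$. So for every prime $\pp$ of $L$, either $y$ is integral at all primes above $\pp$, or $\pp\in\Sigma$ and $y-4\nu^{-2}$ is. By \eqref{eq:K} and Proposition \ref{level}(a), the number $m=\re y$ is integral at $\pp$ in both cases. Hence $m\in\OO_L$.

The algebra $B$ is definite at each outer embedding $\sigma$ and $\gamma\neq\pm1$, so $|\sigma(\tr\gamma)|<2$. By Proposition \ref{level}(b), $0<\sigma(y)<\frac87$. For $j\geq2$ it follows that $0<w_j(m)<\frac87$, so that $m\neq0$ and $|w_j(m(1-m))|\leq\frac14$. If $|m|<3$, the algebraic integer $m(1-m)$ has norm at most $12\cdot4^{1-d}<1$. It is then zero, and $m=1$.
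\end{proof}

Let $\ell_*$ be the translation length of a matrix of trace $2-\nu^2$, which corresponds to $y=1$. By \eqref{eq:T} and Proposition \ref{level}(c), $\ell_*$ tends to infinity with $d$ and $\ell_*=O(d)$.

\begin{prop}\label{systole}
If $n=3$, then $\sys(M)\geq\ell_*$. If $n=2$, then $\sys(M)\geq\ell_*-7\eta$.
\end{prop}

\begin{proof}
Let $\gamma$ and $y$ be as in Lemma \ref{gap}, and put $c=4/\nu^2$, so that $|c|<\frac1{10}$. The translation length $\ell$ of $\gamma$ satisfies
$$4\cosh(\ell/2)=|\tr\gamma-2|+|\tr\gamma+2|=|\nu|^2\varphi(y),\qquad\varphi(y)=|y|+|y-c|.$$
We compare $\varphi(y)$ with $\varphi(1)$, and we may assume $y\neq1$.

\underline{Case 1:} $|\re y|\geq3$.

Here $\varphi(y)\geq6-|c|>2+|c|\geq\varphi(1)$.

\underline{Case 2:} $\re y=1$ and $n=3$.

Write $y=1+iz$ with $z\in\R\setminus\{0\}$. The number $\nu^2(y-1)=(2-\tr\gamma)-\nu^2$ is a nonzero element of $\OO_K$. It is divisible by $256$, because $16\mid\nu$ and $y$ is integral above $2$. Its outer conjugates have absolute value less than $4$. Taking the norm gives
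$$256^{2d}\leq|\nu^2z|^2\,4^{2d-2},$$
and in particular $|z|>8/|\nu|^2=2|c|$. Hence $|z-\im c|>|\im c|$, so $|y-c|>|1-c|$. As also $|y|>1$, we get $\varphi(y)>\varphi(1)$.

\underline{Case 3:} $\re y=1$ and $n=2$.

The algebra $B$ is definite at the embedding $x\mapsto\bar x$, so $\bar y<4/\bar\nu^2\leq1+2\eta$ by Proposition \ref{level}(d). Then $y=2-\bar y>1-2\eta$, and
$$\varphi(y)=2y-c\geq(1-3\eta)\varphi(1).$$
Thus $\cosh(\ell/2)\geq(1-3\eta)\cosh(\ell_*/2)$. Since $\ell_*$ is large and $\eta$ is small, this implies $\ell\geq\ell_*-7\eta$.
\end{proof}

\begin{rmk}\label{rmk:difference}
In both dimensions the short elements lie on the line $\re y=1$. For $n=3$ this line is tangent at $y=1$ to the circle $|y|=1$, so the new traces created by the signs give longer geodesics. For $n=2$ the trace is a nonconstant affine function on the line, and the new traces may fall on either side of $2-\nu^2$. We confine those on the wrong side to a short interval by taking $\bar\nu^2$ close to $4$. This costs a factor $\sqrt\eta$ in the count below, and so $\eta$ cannot be made arbitrarily small.
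\end{rmk}

\section{Kissing number lower bound}\label{sec:count}

If $X\in\Gamma_0$ has trace $\nu$, then
\begin{equation}\label{eq:square}
\gamma=-X^2=1-\nu X
\end{equation}
belongs to $\Gamma$ and has trace $2-\nu^2$. We first count the elements $X$ up to conjugacy in $\Gamma_0$, and then the geodesics of $M$ which they produce. The point needing care is uniformity in the degree of $K$.

\subsection{Elements of trace $\nu$}

For a number field $F$ of degree $m>1$, let $h_F$ be the class number, $\Reg_F$ the regulator, $\mu_F$ the number of roots of unity and $\kappa_F$ the residue of $\zeta_F$ at $1$. The class number formula gives
\begin{equation}\label{eq:cnf}
3^{-m}\kappa_F\sqrt{D_F}\leq\frac{h_F\Reg_F}{\mu_F}\leq\kappa_F\sqrt{D_F}.
\end{equation}
We use two unconditional bounds on the residue:
\begin{equation}\label{eq:residue}
\frac{c_0}{m\,D_F^{1/m}}\leq\kappa_F\leq\left(\frac{e\log D_F}{2(m-1)}\right)^{m-1}.
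\end{equation}
The upper bound, due to Louboutin \cite{Louboutin}, holds for every $F$. The lower bound is due to Stark \cite{Stark}. It holds, with an absolute constant $c_0>0$, whenever $F$ is obtained from $\Q$ by a succession of normal extensions.

\begin{prop}\label{classes}
The maximal order $\OO$ can be chosen so that $\Gamma_0$ has at least $N\sqrt\eta\,R^{-4d}$ conjugacy classes of trace $\nu$.
\end{prop}

\begin{proof}
Let $\lambda$ be the root of $X^2-\nu X+1$ with $|\lambda|>1$, so that $\ell_*=4\log|\lambda|$. Put $E=K(\lambda)$ and $\Omega=\OO_K[\lambda]$. By Proposition \ref{level}, every real place at which $B$ ramifies becomes complex in $E$. For $n=2$, the prime $\qq$ is inert in $E$ and $\Omega$ is maximal at $\qq$.

Let $\OO_1,\dots,\OO_H$ be the left orders of representatives of the right ideal classes of a maximal order of $B$. By Eichler's theorem, $H$ is at most the narrow class number of $K$, so $H\leq4^dh_K$ \cite[Chapter 28]{Voight}. Let $m_i$ be the number of optimal embeddings of $\Omega$ in $\OO_i$, up to conjugation by $\OO_i^\times$. Eichler's trace formula \cite[Sections 30.4 and 30.5]{Voight} says that $\sum_im_i$ is the class number $h(\Omega)$ times a product of local embedding numbers. These are $1$ where $B$ is split and $2$ at $\qq$. So for some $i$ we have
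$$m_i\geq\frac{h(\Omega)}{4^dh_K}.$$
We take $\OO=\OO_i$. The images of $\lambda$ under inequivalent embeddings are nonconjugate elements of $\Gamma_0$ of trace $\nu$.

Write $\Omega=\OO_K+\ff\OO_E$ with $\ff$ an ideal of $\OO_K$. The usual formulas for the class number and the discriminant of a quadratic order give
$$h(\Omega)\geq\frac{h_E\Nm(\ff)\,\theta}{[\OO_E^\times:\Omega^\times]},\qquad\theta=\prod_{\PP\mid\ff}\left(1-\frac1{\Nm(\PP)}\right),\qquad D_E\Nm(\ff)^2=D_K^2\Nm(\nu^2-4).$$
We estimate the terms in turn.

\underline{The discriminant}

The quotient $\Nm(\nu^2-4)/N^2$ is the product of $|1-4/\sigma(\nu)^2|$ over all embeddings $\sigma$ of $K$. The factors lie in $[\frac1{40},\frac17]$ at the outer embeddings and in $[\frac12,2]$ at the distinguished place. For $n=2$ the remaining factor lies in $[\frac\eta4,1]$. Therefore
$$40^{-2d}\eta N^2\leq\Nm(\nu^2-4)\leq N^2.$$

\underline{The units}

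Let $r\leq2d-1$ be the number of real places at which $B$ ramifies. The unit ranks of $K$ and $E$ are $r$ and $r+1$. We compute the regulator of the subgroup of $\Omega^\times$ generated by $\OO_K^\times$ and $\lambda$, omitting one of the two places of $E$ above the distinguished place. The unit $\lambda$ has absolute value $1$ above each of the $r$ real places, so the matrix is block triangular and the regulator is $2^r\Reg_K\cdot(n-1)\log|\lambda|$. Hence
$$[\OO_E^\times:\Omega^\times]\leq4^d\,\ell_*\,\mu_E\,\frac{\Reg_K}{\Reg_E}.$$

\underline{The conductor}

The primes above rational primes $p\leq10^{14}$ contribute at least $\prod_{j=2}^{10^{14}}(1-1/j)^{2d}=10^{-28d}$ to $\theta$. Since $\ff^2$ divides $\nu^2-4$, we have $\Nm(\ff)\leq N$. By \eqref{eq:T} there are thus at most $2\cdot10^{13}d$ other primes dividing $\ff$, and they contribute at least $e^{-d}$. So $\theta\geq R^{-d}$.

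\underline{The residues}

By \eqref{eq:K} and \eqref{eq:residue}, $\kappa_K\leq R^d$. The field $E$ has degree $4d$ and is obtained from $\Q$ by successive quadratic extensions. As $D_E\leq D_K^2N^2$, its root discriminant is bounded independently of $d$. So $1/\kappa_E=O(d)$, and $\kappa_E/(2\ell_*)\geq R^{-d}$ for large $d$.

Combining these estimates with \eqref{eq:cnf} and $\mu_K=2$, we obtain
$$\frac{h(\Omega)}{4^dh_K}\geq\frac{\theta\Nm(\ff)}{16^d\,\ell_*}\cdot\frac{81^{-d}\kappa_E\sqrt{D_E}}{2\kappa_K\sqrt{D_K}}\geq\frac{\theta}{\kappa_K}\cdot\frac{\kappa_E}{2\ell_*}\cdot\frac{N\sqrt\eta}{(16\cdot81\cdot40)^d}\geq N\sqrt\eta\,R^{-4d}.\qedhere$$
\end{proof}

\subsection{Geodesics of length $\ell_*$}

We now take $\OO$ as in Proposition \ref{classes}.

\begin{prop}\label{count}
The manifold $M$ has at least $N^4\,2^{-sd}\sqrt\eta\,R^{-6d}$ primitive closed geodesics of length $\ell_*$.
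\end{prop}

\begin{proof}
Formula \eqref{eq:square} sends distinct $\Gamma_0$-conjugacy classes of trace $\nu$ to distinct $\Gamma_0$-conjugacy classes contained in $\Gamma$. Let $\gamma$ belong to one of the latter, and let $Z$ be its centralizer in $\Gamma_0$. As $\Gamma$ is normal, the class of $\gamma$ splits into
$$[\Gamma_0:\Gamma Z]\geq\frac{[\Gamma_0:\Gamma]}{[Z:\langle\gamma\rangle]}$$
conjugacy classes of $\Gamma$.

The group $Z$ consists of units of relative norm one in $K(\gamma)\cong E$. It acts discretely by translations on the axis of $\gamma$, with a kernel of order at most $\mu_E\leq2(4d)^2$. Let $\varepsilon\in Z$ have the least positive translation length $\ell_0$. It is an algebraic integer of degree at most $4d$ and it is not a root of unity. At most two of its conjugates lie outside the unit circle, and these have modulus $e^{\ell_0/2}$, so its Mahler measure is at most $e^{\ell_0}$.

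Blanksby and Montgomery \cite{BM} proved that a nonzero algebraic integer of degree $m$ which is not a root of unity has Mahler measure at least $1+1/(52m\log6m)$. So $1/\ell_0$ is bounded by a polynomial in $d$, and hence so is
$$[Z:\langle\gamma\rangle]\leq\mu_E\,\ell_*/\ell_0.$$
For large $d$ this index is at most $R^d/2$.

By \eqref{eq:index} and Proposition \ref{classes}, $\Gamma$ has at least $2N^42^{-sd}\sqrt\eta\,R^{-6d}$ conjugacy classes of translation length $\ell_*$. They are primitive, since $\ell_*<2\sys(M)$ by Proposition \ref{systole}. Each unoriented closed geodesic accounts for two of them.
\end{proof}

\subsection{Proof of the main results}

Let $v$ satisfy
\begin{equation}\label{eq:v}
2.1\cdot10^{13}d\leq\log v\leq4.2\cdot10^{13}d,
\end{equation}
and define $T$ by $v=T^3\,2^{-sd}R^{8d}$. Then \eqref{eq:T} holds, and $\vol(M)\leq v$ by \eqref{eq:index}. Since $N\geq TR^{-d}$, Proposition \ref{count} shows that the number of primitive closed geodesics of length $\ell_*$ is at least
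\begin{equation}\label{eq:final}
T^4\,2^{-sd}\sqrt\eta\,R^{-10d}\;\geq\;v^{4/3}\,2^{sd/3}\sqrt\eta\,R^{-21d}\;\geq\;v^{4/3}\sqrt\eta\,\exp(4.4\cdot10^9d).
\end{equation}
In the last step we used $\frac s3\log2>4.62\cdot10^9$ and $21\log R=2.1\cdot10^8$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $n=3$, so that $\eta=1$. By Proposition \ref{systole}, the geodesics counted in \eqref{eq:final} are systoles. Every large $v$ satisfies \eqref{eq:v} for some large power of two $d$, and then $\exp(4.4\cdot10^9d)\geq v^{1/10000}$. When $\log v=2.1\cdot10^{13}d$, the same quantity is at least $v^{1/5000}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
Take $n=2$ and $\log v=2.1\cdot10^{13}d$, and let $S=M$. Its genus $g$ is at most $\area(S)\leq v$, and it tends to infinity with $d$ because $\sys(S)$ does. By \eqref{eq:final}, the number of primitive closed geodesics of length $\ell_*$ is at least
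$$v^{4/3}\exp(2.4\cdot10^9d)\geq v^{4/3+\delta}\geq g^{4/3+\delta}.$$
By Proposition \ref{systole}, $0\leq\ell_*-\sys(S)\leq7\eta\leq v^{-\delta}\leq g^{-\delta}$.
\end{proof}

\begin{rmk}
For these surfaces, Proposition \ref{level}(c) gives $\sys(S)\geq4\log T-20d$, and therefore
$$\sys(S)\geq\left(\frac43+\frac1{1200}\right)\log\area(S).$$
This is incompatible with the bound $\sys(S)\leq\frac43\log\area(S)$ announced for large genus in the preprint \cite{BenM}. The argument given there relies on the eigenvalue estimate $\lambda_k\leq\frac14+Ck/\area(S)$ for all $k\geq1$, which cannot hold with a uniform constant $C$. Indeed, along any sequence of surfaces whose systole length tends to infinity, the number of eigenvalues below $\frac14+\varepsilon$ per unit area converges to the Plancherel measure of that interval. This is of order $\varepsilon^{3/2}$, whereas the estimate would make it at least $\varepsilon/C$.
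\end{rmk}

For closed hyperbolic $3$-manifolds, the growth exponent of the kissing number is thus strictly larger than $\frac43$ and at most $2$. Whether the error $g^{-\delta}$ can be removed from Theorem \ref{thm:surfaces} is a question we leave open.

\end{document}
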